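# The Markov property and conformal invariance for critical $\varphi^4_3$ and Ising fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that scale invariance and a quantitative Markov property imply conformal invariance for three-dimensional ferromagnets. Let $\Phi$ be a Euclidean invariant, scale covariant limit of Ising or $\varphi^4$ models, of dimension $1/2<\Delta<1$. If its block spin field is quasi-local, then the law of $\Phi$ is Möbius covariant and $\Phi$ has a traceless stress tensor. For the critical Ising model on $\mathbb Z^3$, this reduces Polyakov's conjecture to the existence of the scaling limit and its Markov property. Neither of these is proved here. We also prove an unconditional bound on the vector observables of that model, which rules out a virial current as soon as the infrared bound is not saturated. The tools are a correlation inequality for observables that are odd under a reflection, and a Noether theorem for Wilson's renormalization group.

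## 1 Introduction

Two ideas from the early 1970s still organize Euclidean field theory. Nelson [Ne73] encoded the locality of a quantum field in the Markov property of a random distribution. Polyakov [Po70] predicted that critical fluctuations are invariant under all conformal maps, and not only under dilations.

Barashkov and Gunaratnam [BG25] recently proved the Markov property and a form of Segal's gluing axioms for $\varphi^4_3$ on cylinders and tori. Segal's axioms were designed for conformal theories. In three dimensions, the most important candidate for such a theory is the large-scale limit of the critical $\varphi^4_3$ or Ising model. This article shows that, for ferromagnets, a quantitative form of Nelson's property implies Polyakov's.

Polchinski [Pol88] identified the obstruction. A local scale invariant theory can fail to be conformal if it contains a *virial current*, a vector field of dimension exactly $d-1$. He excluded this for $d=2$, and a theorem for $d=4$, under axioms that include a local dilatation current, appeared in [OAI26].

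For the three-dimensional Ising model, Delamotte, Tissier and Wschebor [DTW16] proposed to exclude the virial current by Lebowitz' inequality. That strategy is theirs, and we follow it. Their argument is not a mathematical proof. It assumes that lattice operators with the same formal continuum limit have the same dimension [DPTW19], and it was disputed in [MPRVY19], where the virial current was excluded numerically instead.

Rigorous knowledge of this model has grown quickly. Its subsequential scaling limits are rotation invariant [CLMX26, Q26, W26], and hyperscaling relations are proved in [LMX26]. The preprint [CLMX26], and another one cited in [LMX26], announce in their titles a construction of the Ising conformal field theory. We know these two only through [Q26, LMX26], which quote them for rotation invariance and correlation estimates and do not take scale covariance as known. We therefore make no claim about their overlap with this article.

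### 1.1 Ferromagnetic fields and the Markov property

A *ferromagnet* is a probability measure on $\mathbb R^V$, with $V$ finite, proportional to
$$\exp\Big(\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y\Big)\prod_x\nu(d\sigma_x),\qquad J_{xy}\ge0 .$$
Here $\nu=\delta_1+\delta_{-1}$, or $\nu=e^{-\lambda\sigma^4-\mu\sigma^2}d\sigma$ with $\lambda>0$. A *mirror* is an involution $\theta$ of $V$ which preserves $J$, together with a partition $V=V_+\sqcup V_0\sqcup V_-$. We require that $\theta$ fixes $V_0$ pointwise, that $\theta V_+=V_-$, and that $J_{xy}=0$ for $x\in V_+$ and $y\in V_-\setminus\{\theta x\}$.

**Definition 1.1.** A random distribution $\Phi$ on $\mathbb R^3$ is *ferromagnetic* if there are ferromagnets on sets $V_k\subset\mathbb R^3$ and constants $c_k>0$ with the following properties.

1. The reflection in $\{x_1=0\}$ is a mirror, with $V_\pm=V_k\cap\{\pm x_1>0\}$.
2. The fields $\Phi_k=c_k\sum_x\sigma_x\delta_x$ satisfy $\Phi_k(f)\to\Phi(f)$ in law for all $f\in C_c^\infty$.
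3. $\sup_{k,y}\mathbb E[\Phi_k(\mathbf 1_{B_1(y)})^2]<\infty$.

For a Möbius map $\gamma$ with local scale factor $|\gamma'|$, set $\gamma^*\Phi=|\gamma'|^\Delta\,\Phi\circ\gamma$. We call $\Phi$ *self-similar of dimension $\Delta$* if $\gamma^*\Phi$ has the law of $\Phi$ for all isometries and dilations $\gamma$.

We state the Markov property in terms of Wilson's block spin [WK74]. Let $\rho$ be the standard Gaussian density on $\mathbb R^3$, let $\zeta$ be a white noise independent of $\Phi$, and put
$$\phi=\rho*\Phi,\qquad \psi=\phi+\zeta .$$
The field $\psi$ takes values in the dual $(E,\|\cdot\|)$ of the Hilbert space with squared norm $\int\langle x\rangle^8(|h|^2+|\nabla h|^2+|\nabla\nabla h|^2)$, where $\langle x\rangle=(1+|x|^2)^{1/2}$.

Fix a smooth $\chi:\mathbb R^3\to[0,1]$ supported in $B_1$ and equal to $1$ on $B_{1/2}$. Let $\chi_r=\chi(\cdot/r)$. For deterministic $\psi\in E$ define
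$$m_r(\psi)=\frac{\mathbb E\big[\phi(0)\exp\big(\psi(\chi_r\phi)-\frac12\|\chi_r\phi\|_{L^2}^2\big)\big]}{\mathbb E\big[\exp\big(\psi(\chi_r\phi)-\frac12\|\chi_r\phi\|_{L^2}^2\big)\big]} .$$
By the Cameron–Martin formula, this is the conditional expectation of $\phi(0)$ given $\chi_r\phi+\zeta=\psi$.

**Definition 1.2.** The field $\Phi$ has the *quasi-local Markov property* if there is $p$ such that, for every $N$,
$$|m_{2r}(\psi)-m_r(\psi)|\le C_N\,r^{-N}(1+\|\psi\|)^p,\qquad \forall\psi\in E,\ r=1,2,4,\dots \tag{M}$$

Nelson's property says that exact knowledge of the field around a point makes the exterior useless for predicting it. Property (M) asks the same of a blurred and noisy picture, up to a rapidly decaying error. It formalizes Wilson's assumption that the fixed point has a quasi-local effective action; see [EFS93] for the status of such assumptions.

For a Gaussian self-similar field, the limiting predictor is a linear filter with symbol $ce^{-|k|^2}/(|k|^{3-2\Delta}+ce^{-|k|^2})$. For $1/2\le\Delta<1$, its kernel decays rapidly exactly when $\Delta=1/2$, which is also exactly the Markov case.

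### 1.2 Conformal invariance and the stress tensor

Our main result is the following.

**Theorem 1.3.** *Let $\Phi$ be ferromagnetic and self-similar of dimension $\Delta\in(1/2,1)$, and suppose that (M) holds. Then for every Möbius map $\gamma$, the fields $\gamma^*\Phi$ and $\Phi$ have the same law on $\mathbb R^3\setminus\{\gamma^{-1}(\infty)\}$.*

It is enough that (M) hold for some positive multiple of $\Phi$, so the noise level may be chosen freely. We assume no stress tensor, operator expansion or discreteness of the spectrum. In fact the proof constructs the stress tensor.

For a vector field $\xi$, let $\mathcal L_\xi=\xi\cdot\nabla+\frac\Delta3\operatorname{div}\xi$. Let $\tau_y\psi=\psi(y+\cdot)$. For a real function $f$ with $\hat f\in C_c^\infty$, put $f_L=L^{\Delta-3}f(\cdot/L)$, and define the Schwartz function $g_L$ by $\rho*g_L=f_L$.

**Theorem 1.4.** *Under the same hypotheses, there is a symmetric traceless matrix $T$ of quasi-local functions of $\psi$ (Definition 2.1) such that, for all such $f$ and all $\xi\in C_c^\infty(\mathbb R^3;\mathbb R^3)$,*
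$$\frac{d}{dt}\Big|_{t=0}\mathbb E\cos\big((\Phi+t\mathcal L_\xi\Phi)(f)\big)=\lim_{L\to\infty}\sum_{i,j}\int\partial_j\xi^i(y/L)\operatorname{Cov}\big(T_{ij}(\tau_y\psi),\cos\psi(g_L)\big)\,dy .$$

Now consider the free infinite-volume state $\langle\cdot\rangle$ of the critical nearest-neighbour Ising model on $\mathbb Z^3$. Write
$$g(n)=\langle\sigma_0\sigma_{ne_1}\rangle,\qquad S_n=\sum_{|x|_\infty\le n}\langle\sigma_0\sigma_x\rangle,\qquad \Phi_n=(n^3S_n)^{-1/2}\sum_x\sigma_x\delta_{x/n}.$$

**Corollary 1.5.** *If $\Phi_n$ converges in law as $n\to\infty$, and a positive multiple of the limit satisfies (M), then the limit is Möbius covariant.*

Both hypotheses of the corollary remain unproved here, so we do not obtain conformal invariance of the Ising model outright. We know no non-Gaussian self-similar ferromagnetic field on $\mathbb R^3$ for which (M) has been verified.

### 1.3 Absence of a virial current

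Our last result is unconditional. Call an observable *even* if it is invariant under the spin flip, and *$\theta$-odd* if it changes sign under a reflection $\theta$.

**Theorem 1.6.** *Let $A$ and $B$ be local observables of the critical Ising model on $\mathbb Z^3$. Suppose that $A$ is even, and odd under $x_1\mapsto-x_1$. Then for $n\geq1$,*
$$|\langle A\cdot(B\circ\tau_{ne_2})\rangle|\le C_{A,B}\,\frac{g(\lfloor n/4\rfloor)^2}{n^2}.$$

The first component of a virial current would have correlations of order $n^{-4}$ in this direction. The infrared bound $g(n)\le C/n$ [FSS76] makes the right-hand side $O(n^{-4})$. Any improvement $g(n)=o(1/n)$, such as the one announced in [W26], makes it $o(n^{-4})$. In terms of exponents, even vector observables have dimension at least $2\Delta+1=2+\eta$.

### 1.4 Strategy of proof

Let $K(x)=2x_1x-|x|^2e_1$ generate a special conformal map. By self-similarity, the response to $K$ of an observable of size $L$ is exactly proportional to $L$. We show that it is $o(L)$.

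*Part I: the reflection inequality.* Split the spins into their symmetric and antisymmetric parts $s$ and $t$ under a mirror. An even, $\theta$-odd observable is odd in $s$ and odd in $t$. To correlate with anything, it therefore needs both an $s$-cluster and a $t$-cluster, and these are negatively correlated. Since $t$ vanishes on the mirror, the $t$-cluster costs one more power of the distance.

The variables $s,t$ come from [Le74, MMS77]. The resulting inequality is a second-order analogue of Newman's covariance inequality [N80].

*Part II: the Ward identity.* By (M), the response to a vector field $\xi$ is a covariance with an integral of quasi-local observables. Self-similarity lets us choose the density so that it vanishes whenever $\xi$ generates a similarity. Formal constructions of this kind appear in [Sc76, So15].

For $\xi=K$, only the second derivatives of $\xi$ survive. They multiply observables that are odd under a reflection, so Part I bounds the response by $L^{2-2\Delta+o(1)}+L^{\Delta}=o(L)$. The field $K$ must also be cut off at infinity. We do this so that the cutoff produces a pure shear, to which Part I applies with a further gain.

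### 1.5 Open problems

1. Prove (M) for the critical Ising model, or replace it by an estimate for typical $\psi$. Uniformity in $\psi$ is essential in Proposition 5.2, where $\psi$ is contracted to $0$.
2. Extend Proposition 3.1 to $O(N)$ models.

### 1.6 Paper organization

Section 2 introduces quasi-local observables. Section 3 proves the reflection inequality and Theorem 1.6. Section 4 transfers the inequality to the continuum. Section 5 derives the Ward identity. Section 6 proves Theorems 1.3 and 1.4 and Corollary 1.5.

## 2 Preliminaries

### 2.1 Moment bounds

Write $\sigma(f)=\sum_xf(x)\sigma_x$. By Griffiths' inequalities and [N75], every ferromagnet satisfies
$$\mathbb Ee^{\sigma(f)}\le e^{\frac12\mathbb E\sigma(|f|)^2},\qquad\text{hence}\qquad\|\sigma(f)\|_{L^q}\le C_q\|\sigma(|f|)\|_{L^2}.\tag{2.1}$$

Let $\Phi$ be as in Theorem 1.3. By (2.1) and Definition 1.1, the variables $\Phi_k(f)$ converge jointly in law and in all moments for continuous $f=O(\langle x\rangle^{-4})$. The bound (2.1) passes to $\Phi$.

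The fields $\phi_k=\rho*\Phi_k$ have bounded moments in $L^2(\langle x\rangle^{-4}dx)$, uniformly under translations. This space embeds compactly in $E$, so $\phi_k\to\phi$ in law in $E$. By self-similarity, the covariance of $\Phi$ is
$$G(x-x')=c|x-x'|^{-2\Delta}.$$

The law of $\zeta$, and hence that of $\psi$, has full support in $E$. Two continuous functions of $\psi$ that agree almost surely therefore agree everywhere.

### 2.2 Quasi-local observables

**Definition 2.1.** The class $\mathcal Q$ of *quasi-local* observables consists of the smooth functions $A:E\to\mathbb R$ whose derivatives $D^nA(\psi)$ have smooth kernels with the following property. For all $n\ge1$ and all multi-indices $\alpha$ there is $p$ such that, for every $N$,
$$|\partial^\alpha D^nA(\psi)(x_1,\dots,x_n)|\le C_N(1+\|\psi\|)^p\prod_i\langle x_i\rangle^{-N}.$$

The exponent $p$ does not depend on $N$. This matters because $\|\tau_z\psi\|\le C\langle z\rangle^4\|\psi\|$.

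Pairing a kernel with $\psi$ costs two derivatives, finitely many powers of decay and one power of $\|\psi\|$. Differentiating under the pairing gives the following facts.

- $\mathcal Q$ is an algebra, and it contains $\psi\mapsto\psi(h)$ for Schwartz $h$.
- If $A\in\mathcal Q$, then $A\circ\tau_z\in\mathcal Q$, and so does $\psi\mapsto\partial^\alpha DA(\psi)(x)$ for each $x$.
- The map $z\mapsto A(\tau_z\psi)$ is smooth. Its partial derivatives are $A_i(\tau_z\psi)$, where $A_i(\psi)=-\psi(\partial_iDA(\psi))$ belongs to $\mathcal Q$.
- For $h\in C_c^\infty$, the integral of $x\mapsto h(x)A(\tau_x\psi)$, and its pairing with $\psi$, belong to $\mathcal Q$.

**Lemma 2.2.** *Under (M), there is $m\in\mathcal Q$ with $m(\psi)=\mathbb E[\phi(0)\mid\psi]$.*

*Proof.* Let $\langle\cdot\rangle_{r,\psi}$ be the tilted measure defining $m_r(\psi)$. By Jensen's inequality, its normalizing constant is at least $e^{-Cr^3}$. Moreover $\psi(\chi_r\phi)=\Phi(h)$, where
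$$|h(x)|=|\rho*(\chi_r\psi)(x)|\le Cr^4\|\psi\|\,e^{-\operatorname{dist}(x,B_r)^2/4}.$$
By (2.1), the density of $\langle\cdot\rangle_{r,\psi}$ has $L^2$ norm at most $e^{\Lambda}$, with $\Lambda=Cr^{14}(1+\|\psi\|)^2$.

Each $\partial^\alpha\phi(x)$ is sub-Gaussian, uniformly in $x$. The Cauchy–Schwarz inequality applied to its tails gives
$$\langle|\partial^\alpha\phi(x)|^n\rangle_{r,\psi}\le C_{n,\alpha}\Lambda^{n/2}.$$
The kernel $D^nm_r(\psi)$ is $\prod_i\chi_r(x_i)$ times the joint cumulant of $\phi(0),\phi(x_1),\dots,\phi(x_n)$. It is thus supported in $B_r^n$, and each of its derivatives is bounded by $C_{n,\alpha}\Lambda^{(n+1)/2}$.

Set $d_r=m_{2r}-m_r$. On $[-1,1]$ one has
$$|u'(0)|\le C\sup|u|+C(\sup|u|\,\sup|u''|)^{1/2}.$$
Apply this repeatedly, first along the lines $\psi+t\delta_x$ (note that $\sup_x\|\delta_x\|<\infty$), and then in the variables $x_i$. Since $N$ in (M) is arbitrary, we obtain
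$$|\partial^\alpha D^nd_r(\psi)|\le C_Nr^{-N}(1+\|\psi\|)^{p(n,\alpha)}\qquad\text{for all }N.$$
These kernels are supported in $B_{2r}^n$. Summing over dyadic $r$ shows that $m=\lim m_r$ belongs to $\mathcal Q$.

Finally, let $\psi_r=\chi_r\phi+\zeta$. For bounded continuous $F$ we have $\mathbb E[\phi(0)F(\psi_r)]=\mathbb E[m_r(\psi_r)F(\psi_r)]$. Since $\psi_r\to\psi$ in $L^q(\Omega;E)$ for all $q$, we may let $r\to\infty$. ∎

## 3 The reflection inequality

### 3.1 Statement and proof

Consider a ferromagnet with a mirror $\theta$. For $a,b:V\to[0,\infty)$, define
$$a^+=\tfrac12(a+a\circ\theta),\qquad a^-=(\mathbf 1_{V_+}-\mathbf 1_{V_-})\,a^+,\qquad\Gamma^\pm=\mathbb E[\sigma(a^\pm)\sigma(b^\pm)].$$

**Proposition 3.1.** *Let $A,B\in C^2(\mathbb R^V)$ satisfy*
$$|\partial_x\partial_yA|\le N(\sigma)\,a(x)a(y),\qquad|\partial_x\partial_yB|\le b(x)b(y),$$
*where $N\geq0$ is convex and of polynomial growth. Suppose that $A$ is even and $\theta$-odd. Then for $0<\varepsilon<1$,*
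$$|\mathbb E[AB]|\le C_\varepsilon\|N\|_{L^{2/\varepsilon}}\,(\Gamma^+\Gamma^-)^{1-\varepsilon}\,\big(\mathbb E\sigma(a)^2\,\mathbb E\sigma(b)^2\big)^\varepsilon.\tag{3.1}$$
*If $N\equiv1$, then $|\mathbb E[AB]|\le\Gamma^+\Gamma^-$. For Ising spins, the bounds on $A$ and $B$ are needed only on $[-1,1]^V$.*

*Proof.* Put $s_x=\frac12(\sigma_x+\sigma_{\theta x})$ on $V_+\cup V_0$, and $t_x=\frac12(\sigma_x-\sigma_{\theta x})$ on $V_+$. The interaction becomes
$$\sum J^s_{xy}s_xs_y+\sum J^t_{xy}t_xt_y+\sum J_{x,\theta x}(s_x^2-t_x^2),\qquad J^s,J^t\ge0 .$$
The single-site weights are even in $s_x$ and in $t_x$. Given the moduli $|s|$ and $|t|$, the signs of $s$ and of $t$ are therefore independent zero-field Ising models, with couplings $J^s_{xy}|s_x||s_y|$ and $J^t_{xy}|t_x||t_y|$.

*Step 1: negative correlation.* We recall the proof of Lebowitz' inequality
$$\mathbb E[s_xs_{x'}t_yt_{y'}]\le\mathbb E[s_xs_{x'}]\,\mathbb E[t_yt_{y'}].\tag{3.2}$$
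By Griffiths' inequalities, the partition functions of the two sign models are log-supermodular in $|s|$ and in $|t|$ respectively.

For $\varphi^4$ spins, the only term coupling the two families of moduli is $\prod_xe^{-12\lambda s_x^2t_x^2}$. So the law of $(|s|,-|t|)$ satisfies the FKG lattice condition. For Ising spins $|t|=1-|s|$ on $V_+$, and the law of $|s|$ satisfies that condition.

Given the moduli, the expectation of $s_xs_{x'}t_yt_{y'}$ is an increasing function of $|s|$ times an increasing function of $|t|$, again by Griffiths. The FKG inequality yields (3.2).

*Step 2: expansion in cluster signs.* Sample the Edwards–Sokal clusters of both sign models. Let $\mathcal C$ be the $\sigma$-algebra generated by the moduli and the clusters. Then
$$\sigma=\sum_C\epsilon_Cu_C+\sum_D\epsilon_Dv_D .$$
Here $C$ runs over the $s$-clusters and $D$ over the $t$-clusters. The function $u_C$ is the symmetric extension of $|s|\mathbf 1_C$, and $v_D$ is the antisymmetric extension of $|t|\mathbf 1_D$. Given $\mathcal C$, the $\epsilon$'s are independent fair signs.

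The mirror sends $(s,t)$ to $(s,-t)$, and the spin flip sends it to $(-s,-t)$. Hence $A$ is odd in $t$ and odd in $s$. Expand $A$ and $B$ in monomials in the signs. Every monomial of $A$ contains at least one $\epsilon_C$ and at least one $\epsilon_D$.

Let $\partial_{CD}A$ be the coefficient of $\epsilon_C\epsilon_D$, viewed as a function of the other signs. Parseval's identity and the Cauchy–Schwarz inequality give
$$|\mathbb E[AB\mid\mathcal C]|\le\sum_{C,D}\mathbb E[(\partial_{CD}A)^2\mid\mathcal C]^{1/2}\;\mathbb E[(\partial_{CD}B)^2\mid\mathcal C]^{1/2}.$$

Now $\partial_{CD}A$ is the average of $D^2A[u_C,v_D]$ over $(\epsilon_C,\epsilon_D)\in[-1,1]^2$. Put $a(C)=\sum_xa(x)u_C(x)$ and $a(D)=\sum_xa(x)|v_D(x)|$. By convexity, $|\partial_{CD}A|$ is at most $a(C)a(D)$ times the largest value of $N$ at the four corners. Similarly $|\partial_{CD}B|\le b(C)b(D)$. It follows that
$$|\mathbb E[AB]|\le2\,\mathbb E[\mathcal NQ],\qquad\mathcal N=\mathbb E[N^2\mid\mathcal C]^{1/2},\qquad Q=\sum_Ca(C)b(C)\sum_Da(D)b(D).$$
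When $N\equiv1$ the factor $2$ is absent.

*Step 3: conclusion.* We have $\sigma(a^+)=\sum_C\epsilon_Ca(C)$ and $\sigma(a^-)=\sum_D\epsilon_Da(D)$. Therefore
$$Q=\mathbb E[\sigma(a^+)\sigma(b^+)\sigma(a^-)\sigma(b^-)\mid\mathcal C].$$
By (3.2), $\mathbb EQ\le\Gamma^+\Gamma^-$. By (2.1), $\|Q\|_{L^2}\le C\,\mathbb E\sigma(a)^2\,\mathbb E\sigma(b)^2$. Hölder's inequality gives
$$\mathbb E[\mathcal NQ]\le(\mathbb EQ)^{1-\varepsilon}\,\|\mathcal N\|_{L^{2/\varepsilon}}\|Q\|_{L^2}^\varepsilon,$$
and (3.1) follows. ∎

**Remark 3.2.** Take two independent copies $\sigma,\sigma'$ of a ferromagnet, with the mirror that exchanges them. If $A$ is even, then $A(\sigma)-A(\sigma')$ is even and odd under this mirror. So for every even $A$, the bound (3.1) holds for $|\operatorname{Cov}(A,B)|$, with $\Gamma^+\Gamma^-$ replaced by $\mathbb E[\sigma(a)\sigma(b)]^2$.

### 3.2 Proof of Theorem 1.6

We may assume that $n$ is large. In this proof $G(x)=\langle\sigma_0\sigma_x\rangle$. By [MMS77], $g$ is nonincreasing and $G(x)\le g(|x|_\infty)$.

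View $A$ and $B$ as multilinear polynomials in the spins of a centred box $\Lambda$. Apply Proposition 3.1 in a large centred cube, with $N\equiv1$, $a=C\mathbf 1_\Lambda$ and $b=C\mathbf 1_{\Lambda+ne_2}$, and let the cube grow.

Then $\Gamma^+\le Cg(\lfloor n/4\rfloor)$. Also, $\Gamma^-$ is a sum of boundedly many differences $G(k,n',j)-G(k',n',j)$, with $k,k',j$ and $n'-n$ bounded.

Reflection positivity gives the spectral representation
$$G(k,n,j)=\int\lambda^n\cos(kp_1)\cos(jp_3)\,d\mu(\lambda,p_1,p_3),$$
with $\mu\ge0$ and $\lambda\in[0,1]$; see [ADC21]. Since $1-\cos kp\le k^2(1-\cos p)$, each difference is at most $Cd(n')$ in absolute value, where
$$d(n)=G(0,n,0)-G(1,n,0)\ge0 .$$
With $v=e_1+e_2$, we have the identity
$$d(n+1)+d(n-1)=\big[g(n+1)-2g(n)+g(n-1)\big]-\big[G(ne_2+v)-2G(ne_2)+G(ne_2-v)\big].$$
The first bracket is $\int\lambda^{n-1}(1-\lambda)^2d\mu\le Cn^{-2}g(\lfloor n/2\rfloor)$.

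For the second bracket, use reflection positivity in the plane $x_1+x_2=0$. Translation by $v$ defines a self-adjoint contraction $P$ on the associated Hilbert space. It is positive, by reflection positivity in the plane $x_1+x_2=1$.

Let $k=\lfloor n/2\rfloor$ and $x=ne_2-kv$, so that $x_1+x_2\in\{0,1\}$. The second bracket equals $(\sigma_0,P^{k-1}(1-P)^2\sigma_x)$. With $j=\lfloor n/7\rfloor$, its absolute value is at most
$$Cn^{-2}\|P^j\sigma_0\|\,\|P^j\sigma_x\|\le Cn^{-2}g(2j).$$
Hence $\Gamma^-\le Cn^{-2}g(\lfloor n/4\rfloor)$, and the theorem follows. ∎

## 4 Estimates on local observables

From now on $\Phi$ is as in Theorem 1.3. Since $\Delta>1/2$, we can fix $\varepsilon>0$ such that
$$(2\Delta+1)(1-\varepsilon)>2.\tag{4.1}$$

Fix $f$ with $\hat f\in C_c^\infty$, and for $L\ge1$ set
$$F_L=\cos\psi(g_L),\qquad b(x)=CL^{\Delta-3}\langle x/L\rangle^{-10}.$$
The function $g_L$ is obtained from $e^{-\nabla^2/2L^2}f$ by the same rescaling as $f_L$. So $|f_L|,|g_L|\le b$, with $C$ independent of $L$. In particular $\|g_L\|_{L^2}\to0$.

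For a large fixed $p$, let $\|A\|_*$ be the smallest constant such that
$$|A(\psi)|+\langle x\rangle^{10}|DA(\psi)(x)|+\langle x\rangle^{10}\langle x'\rangle^{10}|D^2A(\psi)(x,x')|\le\|A\|_*(1+\|\psi\|)^p .$$

**Lemma 4.1.** *Let $A\in\mathcal Q$ be even, with $\|A\|_*\le1$, and let $c(y)=|\operatorname{Cov}(A(\tau_y\psi),F_L)|$.*

*(a) We have*
$$c(y)\le C\big(L^{-2\Delta}\langle y/L\rangle^{-4\Delta}\big)^{1-\varepsilon}+Cb(y).$$

*(b) If $A$ is odd under the reflection in a plane $\Pi_0\ni0$, then*
$$c(y)\le C\big(L^{-2\Delta-1}\langle y/L\rangle^{-4\Delta-1}\big)^{1-\varepsilon}+Cb(y).$$

*(c) If in addition $y\in\Pi_0$, then $c(y)\le C_L\langle y\rangle^{-(4\Delta+2)(1-\varepsilon)}$.*

*The constants $C$ do not depend on $L$, $y$ or $\Pi_0$.*

*Proof.* Let $a(x)=\langle x-y\rangle^{-10}$. We first condition on $\Phi$. By Gaussian interpolation, the conditional covariance equals
$$\int_0^1\mathbb E\big[\big(D(A\circ\tau_y)(\phi+\zeta),\,DF_L(\phi+\zeta_u)\big)_{L^2}\,\big|\,\Phi\big]\,du,$$
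where $\zeta_u=u\zeta+\sqrt{1-u^2}\,\zeta'$ and $\zeta'$ is an independent white noise. The mean of its absolute value is at most $C\int ab\le Cb(y)$.

It remains to bound the covariance of $\bar A=\mathbb E[A(\tau_y\psi)\mid\Phi]$ and $\bar F=e^{-\|g_L\|_2^2/2}\cos\Phi(f_L)$. As functions of $\Phi$, their second derivatives have kernels bounded by
$$C(1+\|\tau_y\phi\|)^p\,a(x)a(x')\qquad\text{and}\qquad b(x)b(x')$$
respectively. The variances of $\Phi(a)$ and $\Phi(b)$, and the moments of $\|\tau_y\phi\|$, are bounded uniformly in $y$ and $L$. We also have
$$G(a,b):=\iint a(x)\,G(x-x')\,b(x')\,dx\,dx'\le CL^{-\Delta}\langle y/L\rangle^{-2\Delta}.$$
Applying Remark 3.2 to $\Phi_k$ and letting $k\to\infty$ proves (a).

In cases (b) and (c), $\bar A$ is even, and odd under the reflection $\theta$ in $\Pi=y+\Pi_0$. By Euclidean invariance we may move $\Pi$ to $\{x_1=0\}$. We then apply Proposition 3.1 to $\Phi_k$ and let $k\to\infty$.

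The discontinuity of $a^-$ and $b^-$ along $\Pi$ is harmless. Indeed, covariances are nonnegative, so the contribution of a thin slab is dominated by that of a continuous cutoff, which is small in the limit. We obtain
$$|\mathbb E[\bar A\bar F]|\le C(\Gamma^+\Gamma^-)^{1-\varepsilon}.$$
Since $a$ is $\theta$-symmetric, $\Gamma^+=G(a,b)$. With $H$ one side of $\Pi$,
$$\Gamma^-=2\iint_{H\times H}a(x)\,b^+(x')\,\big[G(x-x')-G(x-\theta x')\big]\,dx\,dx'.$$

Let $r=|x-x'|$, and let $u,u'$ be the distances from $x,x'$ to $\Pi$. Then $|x-\theta x'|^2=r^2+4uu'$, so the bracket is at most
$$Cr^{-2\Delta}\min(1,uu'/r^2).\tag{4.2}$$
As $u'\le u+r$, this is at most $Cu\,r^{-2\Delta-1}$. We have $u\le|x-y|$ and $2\Delta+1<3$. Hence
$$\Gamma^-\le CL^{-\Delta-1}\langle y/L\rangle^{-2\Delta-1},$$
which proves (b).

In case (c), $\Pi$ also contains the origin, so $b^+=b$ and $u'\le|x'|$. We bound (4.2) by $C\langle u\rangle\langle u'\rangle r^{-2\Delta}\langle r\rangle^{-2}$. This gives $\Gamma^-\le C_L\langle y\rangle^{-2\Delta-2}$ and proves (c). ∎

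## 5 The Ward identity

### 5.1 Action of vector fields on the block spin

For a smooth function $P$, define the differential operator
$$M_P=P+\tfrac12\nabla^2P+\sum_i(\partial_iP)\,\partial_i+\tfrac12\sum_{i,j}(\partial_i\partial_jP)\,\partial_i\partial_j .$$
For a vector field $\xi$, put $\Lambda_\xi=\sum_iM_{\xi^i}\partial_i+\frac\Delta3M_{\operatorname{div}\xi}$. This construction is linear in $\xi$ and commutes with isometries. Since $\rho*(x_iu)=(x_i+\partial_i)(\rho*u)$, we have
$$\rho*(\mathcal L_\xi\Phi)=\Lambda_\xi\phi\qquad\text{if $\xi$ is a polynomial of degree at most }2.\tag{5.1}$$

For $F\in\mathcal Q$, define the *response*
$$\mathcal R(\xi,F)=\mathbb E\big[DF(\psi)[\Lambda_\xi\phi]\big].$$
Let $\mathfrak s$ be the space of affine vector fields generating translations, rotations and dilations. If $\xi\in\mathfrak s$ has flow $\gamma_t$, then $\mathbb EF(\rho*\gamma_t^*\Phi+\zeta)$ does not depend on $t$. Differentiating at $t=0$ and using (5.1), we find
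$$\mathcal R(\xi,F)=0,\qquad\forall\xi\in\mathfrak s,\ F\in\mathcal Q.\tag{5.2}$$

Fix a radial function $\varrho\in C_c^\infty(B_1)$ with integral $1$. Note that $\varrho*\xi=\xi$ for affine $\xi$. The group $O(3)$ acts on fields by $O\psi=\psi\circ O^{-1}$, and on vector fields by push-forward.

**Lemma 5.1.** *There is an even $\mathcal T\in\mathcal Q^3$, with $\mathcal T(O\psi)=O\mathcal T(\psi)$ for $O\in O(3)$, for which the following holds. Put $\mathcal T_z=\mathcal T\circ\tau_z$ and $W_\xi=\int\xi(z)\cdot\mathcal T_z\,dz$. Then*
$$\mathcal R(\varrho*\xi,F)=\mathbb E[W_\xi F]=\operatorname{Cov}(W_\xi,F),\qquad\forall\xi\in C_c^\infty,\ F\in\mathcal Q.\tag{5.3}$$

*Proof.* Write $m_x=m(\tau_x\psi)=\mathbb E[\phi(x)\mid\psi]$ and $m_h=\int h(x)m_x\,dx$. Let $h\in C_c^\infty$ and $D_hF=DF[h]$. For square-integrable functions $Z$ of $\Phi$, Gaussian integration by parts in $\zeta$ gives
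$$\mathbb E[Z\,D_hF]=\mathbb E[Z\,\zeta(h)F].$$
With $Z=1$, this reads
$$\mathbb E[D_hF]=\mathbb E[(\psi(h)-m_h)F].\tag{5.4}$$
Now take $Z=\phi(x)$, and compare the result with (5.4) applied to $m_xF$. This yields
$$\mathbb E[\phi(x)\phi(x')\mid\psi]=m_xm_{x'}+Dm(\tau_x\psi)(x'-x).\tag{5.5}$$

Let $\Lambda=\Lambda_{\varrho e_i}$, a differential operator with coefficients in $C_c^\infty$. Define
$$\mathcal T^i=\mathbb E[\zeta(\Lambda\phi)\mid\psi]=\psi(\Lambda m_\cdot)-\mathbb E\Big[\int\phi\,\Lambda\phi\,\Big|\,\psi\Big].$$
By Lemma 2.2, (5.5) and the facts listed in Section 2.2, $\mathcal T^i$ has a version in $\mathcal Q$. The stated symmetries hold almost surely, and hence everywhere.

Gaussian integration by parts gives $\mathcal R(\varrho e_i,F)=\mathbb E[\zeta(\Lambda\phi)F]=\mathbb E[\mathcal T^iF]$. Translating by $z$ and integrating against $\xi^i(z)$ proves the first equality in (5.3). Taking $F=1$ shows that $\mathbb EW_\xi=0$. ∎

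### 5.2 A density that vanishes on similarities

Define
$$\mathcal J_z(\psi)=\int_0^1D\mathcal T_z(u\psi)[\varrho\psi]\,du .$$
The kernels of $\mathcal T_z$ decay rapidly away from $z$, with a prefactor $\langle z\rangle^{4p}$ whose exponent does not depend on the decay rate. In $\mathcal J_z$ and in each of its derivatives, one argument of such a kernel is confined to $B_1$. Hence $\mathcal J_z\in\mathcal Q^3$, with exponents independent of $z$ and constants that decay faster than any power of $|z|$. In particular, for a suitable $p$,
$$\|\mathcal J_z\|_*\le C_N\langle z\rangle^{-N}\qquad\text{for all }N.\tag{5.6}$$

For a smooth vector field $\xi$ of polynomial growth, we may thus define
$$U[\xi]=\int\xi(z)\cdot\mathcal J_z\,dz\in\mathcal Q.$$

**Proposition 5.2.** *The map $U$ has the following properties.*

*(i) $U[\xi]$ is even. If $\xi$ changes sign under a reflection $\theta\in O(3)$, then $U[\xi]$ is $\theta$-odd.*

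*(ii) $U[\xi]=0$ for every $\xi\in\mathfrak s$.*

*(iii) For $\xi\in C_c^\infty$ and $F\in\mathcal Q$,*
$$\mathcal R(\varrho*\xi,F)=\int\operatorname{Cov}\big(U[\xi(y+\cdot)](\tau_y\psi),F\big)\,dy .$$

*Proof.* Part (i) follows from the symmetries of $\mathcal T$ and $\varrho$.

For (ii), let $h\in C_c^\infty$. The integral
$$\mathcal D_\xi(\psi)[h]=\int\xi(z)\cdot D\mathcal T_z(\psi)[h]\,dz$$
converges for $\xi$ of polynomial growth and is continuous in $\psi$. Given $F\in\mathcal Q$, put $F^h=(\psi(h)-m_h)F-D_hF$, which belongs to $\mathcal Q$. For compactly supported $\xi$, (5.4) and (5.3) give
$$\mathbb E\big[\mathcal D_\xi[h]\,F\big]=\mathbb E[(D_hW_\xi)F]=\mathbb E[W_\xi F^h]=\mathcal R(\varrho*\xi,F^h).$$

Apply this to $\chi_r\xi$ with $\xi\in\mathfrak s$, and let $r\to\infty$. All kernels decay rapidly, so both ends converge. By (5.2), the limit of the right-hand side is zero.

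Since $F$ is arbitrary, $\mathcal D_\xi[h]=0$ almost surely. By full support, it vanishes for every $\psi\in E$. The kernel of $\mathcal D_\xi(\psi)$ is smooth, so it also vanishes on compactly supported distributions. Therefore
$$U[\xi](\psi)=\int_0^1\mathcal D_\xi(u\psi)[\varrho\psi]\,du=0 .$$

For (iii), write $\psi=\int\varrho(\cdot-y)\,\psi\,dy$. Then
$$\mathcal T_z(\psi)-\mathcal T(0)=\int_0^1D\mathcal T_z(u\psi)[\psi]\,du=\int\mathcal J_{z-y}(\tau_y\psi)\,dy .$$
Integrate against $\xi(z)$ and use (5.3). Fubini's theorem applies by (5.6) and the stationarity of $\psi$. ∎

## 6 Proofs of the main theorems

### 6.1 Taylor expansion of the response

Let $\xi$ be smooth and supported in $B_S$, with $S\ge1$. Expand
$$\xi(y+z)=\xi(y)+\ell_y(z)+q_y(z)+r_y(z),$$
where $\ell_y$ is linear and $q_y$ is quadratic in $z$. The constant term is killed by $U$. Proposition 5.2 thus gives
$$\mathcal R(\varrho*\xi,F_L)=I_1+I_2+I_3,\tag{6.1}$$
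the three terms coming from $\ell_y$, $q_y$ and $r_y$ respectively.

The monomial vector field $z_iz_je_k$ changes sign under $z\mapsto-z$. It therefore changes sign under at least one coordinate reflection, and Lemma 4.1(b) applies to $U[z_iz_je_k]$. By (4.1) we have $(4\Delta+1)(1-\varepsilon)>3$, so the bound is integrable in $y$. We obtain
$$|I_2|\le\|\nabla\nabla\xi\|_\infty\,\omega(L),\qquad\omega(L):=C\big(L^{3-(2\Delta+1)(1-\varepsilon)}+L^\Delta\big)=o(L).\tag{6.2}$$
The last equality uses (4.1) and $\Delta<1$.

Next, $|r_y(z)|\le C\|\nabla\nabla\nabla\xi\|_\infty|z|^3$, and $r_y(z)=0$ when $|y|>S+|z|$. By (5.6) and Lemma 4.1(a),
$$|I_3|\le C\|\nabla\nabla\nabla\xi\|_\infty\int\langle y/S\rangle^{-10}\Big[\big(L^{-2\Delta}\langle y/L\rangle^{-4\Delta}\big)^{1-\varepsilon}+b(y)\Big]dy .\tag{6.3}$$

### 6.2 Proof of Theorem 1.3

Recall that $K(x)=2x_1x-|x|^2e_1$. Define
$$\mathcal I(f)=\mathbb E\big[\sin\Phi(f)\;(\mathcal L_K\Phi)(f)\big].$$
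Since $K$ is homogeneous of degree two, self-similarity gives $\mathcal I(f_L)=L\,\mathcal I(f)$. By (5.1), averaging over $\zeta$,
$$\mathcal R(K,F_L)=-e^{-\|g_L\|_2^2/2}\,L\,\mathcal I(f).\tag{6.4}$$

*Step 1: the cutoff.* Let $\alpha$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\beta(r)=\int_r^\infty s^2\alpha'(s)\,ds$, and for $R\ge1$ define
$$\xi_1(x)=\alpha(|x|)K(x)+\beta(|x|)e_1,\qquad\xi_R(x)=R^2\xi_1(x/R).$$
Then $\xi_R$ is supported in $B_{2R}$, its second derivatives are $O(1)$, and its third derivatives are $O(1/R)$.

On $B_{R-1}$ we have $\varrho*\xi_R=K+c_Re_1$, with $c_R=O(R^2)$. The constant field contributes nothing, by (5.2), and $g_L$ is a Schwartz function. Hence, for fixed $L$,
$$\mathcal R(\varrho*\xi_R,F_L)\to\mathcal R(K,F_L)\qquad\text{as }R\to\infty .$$

*Step 2: the strain.* Write $\hat y=y/|y|$ and $w=e_1-\hat y_1\hat y$, so that $w\perp y$. We have $\beta'(r)=-r^2\alpha'(r)$ and $K(y)-|y|^2e_1=-2|y|^2w$. The linear part of $\xi_R$ at $y$ is therefore
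$$\ell_y(z)=\alpha(|y|/R)\,(z\cdot\nabla)K(y)-\frac{2|y|^2}R\,\alpha'(|y|/R)\,(\hat y\cdot z)\,w .$$

The first term belongs to $\mathfrak s$, because $(z\cdot\nabla)K(y)=2y_1z+2z_1y-2(y\cdot z)e_1$. It is killed by $U$.

The second term has size $O(R)$ and vanishes unless $R\le|y|\le2R$. For $w\ne0$, it changes sign under the reflection in the plane $w^\perp$, and this plane contains both $0$ and $y$. Lemma 4.1(c) and (4.1) give
$$|I_1|\le C_LR^{4-(4\Delta+2)(1-\varepsilon)}\to0\qquad\text{as }R\to\infty .$$

*Step 3: the Ward identity for $K$.* By (4.1), $4\Delta(1-\varepsilon)>2$. So (6.3) with $S=2R$ shows that $I_3\to0$ as $R\to\infty$, for fixed $L$. Combining (6.1), (6.2) and (6.4), we obtain
$$e^{-\|g_L\|_2^2/2}\,L\,|\mathcal I(f)|\le C\omega(L)=o(L).$$
Thus $\mathcal I(f)=0$. By density, this holds for every real Schwartz function $f$.

*Step 4: finite transformations.* Let $\mathsf S_n$ be the $n$-th moment of $\Phi$, a distribution on $(\mathbb R^3)^n$. The odd moments vanish. Expanding $\mathcal I(tf)=0$ in powers of $t$ and polarizing, we find
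$$\sum_{i=1}^n\mathcal L_\xi^{(x_i)}\mathsf S_n=0\tag{6.5}$$
for $\xi=K$. The fields in $\mathfrak s$ and the rotations of $K$ span all conformal Killing fields, so (6.5) holds for all of these.

Let $\gamma$ be a Möbius map with pole $o=\gamma^{-1}(\infty)$. Let $x_1,\dots,x_n$ be points different from $o$, not necessarily distinct. Join $\infty$ to $o$ by a smooth path avoiding the $x_i$. Lift it to a smooth path $\gamma_t$ of Möbius maps having these poles, with $\gamma_1=\gamma$. Then $\gamma_0$ is a similarity.

By (6.5), $\gamma_t^*\mathsf S_n$ is independent of $t$ in a neighbourhood of $(x_1,\dots,x_n)$. Hence $\gamma^*\mathsf S_n=\mathsf S_n$ on $(\mathbb R^3\setminus\{o\})^n$. By (2.1), the moments determine the law. ∎

### 6.3 Proof of Theorem 1.4

Set $T_{ij}=U[z_je_i]$. By Proposition 5.2(ii), this matrix is symmetric and traceless. Apply (6.1) to $\xi_L=L\xi(\cdot/L)$. Then $I_1$ is exactly the expression under the limit in the theorem. By (6.2) and (6.3),
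$$|I_2|\le CL^{-1}\omega(L)\to0,\qquad|I_3|\le C\big(L^{1-2\Delta(1-\varepsilon)}+L^{\Delta-2}\big)\to0 .$$

It remains to identify the left-hand side of (6.1). Each term of $\Lambda_\xi-\mathcal L_\xi$ carries two more derivatives than $\mathcal L_\xi$, and hence a factor $L^{-2}$ after rescaling. After rescaling, the convolutions with $\rho$ and $\varrho$ tend to the identity. By self-similarity,
$$\mathcal R(\varrho*\xi_L,F_L)=-e^{-\|g_L\|_2^2/2}\,\mathbb E\big[\sin\Phi(f)\,\Phi(h^L)\big],$$
where $h^L\to\mathcal L_\xi^*f$ in Schwartz space. This converges to $-\mathbb E[\sin\Phi(f)\,(\mathcal L_\xi\Phi)(f)]$, which is the derivative in the theorem. ∎

### 6.4 Proof of Corollary 1.5

We use [Q26, Theorems 1.1 and 1.2(i)]. They state that every subsequential limit of $\Phi_n$ is nonzero and $O(3)$ invariant, that the moments converge, and that the limiting moments are real analytic away from coinciding points.

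Let $\Phi$ be the limit. It is translation invariant and reflection positive. Comparing $\Phi_{kn}$ with $\Phi_n$ shows that $\Phi(f(\cdot/L))$ has the law of $\kappa(L)\Phi(f)$ for rational $L$. Computing variances shows that $\kappa$ extends to a continuous multiplicative function. So $\Phi$ is self-similar of some dimension $\Delta$, and
$$S_{2n}/S_n\to2^{3-2\Delta}.$$
This also gives the variance bound in Definition 1.1. Approximating the infinite-volume state by free cubes, we see that $\Phi$ is ferromagnetic.

The bounds $cn\le S_n\le Cn^2$ of [Si80, FSS76] give $1/2\le\Delta\le1$. By [MMS77],
$$cn^3g(3n)\le S_n,\qquad S_{2n}-S_n\le Cn^3g(n).$$
Hence $g(n)=n^{-2\Delta+o(1)}$, so the exponent $\eta=2\Delta-1$ exists. Whenever it exists, $\eta\le1/2$ [DCP25, Theorem 1.5]. Thus $\Delta\le3/4$. If $\Delta>1/2$, Theorem 1.3 applies.

Suppose that $\Delta=1/2$. Then $G$ is harmonic away from the origin, so $\nabla^2\Phi$ is a null vector for reflection positivity. The four-point cumulant $U_4$ is therefore harmonic in $x_1$ wherever a plane separates $x_1$ from the other three points. By analyticity, it is harmonic at all noncoinciding points.

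For every pairing of the four points, $|U_4|\le2G(x_i-x_j)G(x_k-x_l)$ [A82]. So $U_4$ has no mass at coinciding points and, as a function of $x_1$, is bounded and vanishes at infinity. Hence $U_4=0$, and $\Phi$ is Gaussian by [N75]. It is then the massless free field, which is Möbius covariant. ∎

## References

[A82] M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, *Comm. Math. Phys.* 86 (1982).

[ADC21] M. Aizenman, H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\varphi^4_4$ models, *Ann. of Math.* 194 (2021).

[BG25] N. Barashkov, T. S. Gunaratnam, The Markov property for $\varphi^4_3$ on the cylinder, arXiv preprint (2025).

[CLMX26] Chang, Liu, Ma, Xu, From the 3D lattice Ising model to the Ising CFT, preprint (2026).

[DCP25] H. Duminil-Copin, R. Panis, New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions, *Comm. Math. Phys.* 406 (2025).

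[DPTW19] G. De Polsi, M. Tissier, N. Wschebor, Conformal invariance and vector operators in the $O(N)$ model, arXiv:1907.09981.

[DTW16] B. Delamotte, M. Tissier, N. Wschebor, Scale invariance implies conformal invariance for the three-dimensional Ising model, *Phys. Rev. E* 93 (2016), arXiv:1501.01776.

[EFS93] A. van Enter, R. Fernández, A. Sokal, Regularity properties and pathologies of position-space renormalization-group transformations, *J. Stat. Phys.* 72 (1993).

[FSS76] J. Fröhlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, *Comm. Math. Phys.* 50 (1976).

[Le74] J. Lebowitz, GHS and other inequalities, *Comm. Math. Phys.* 35 (1974).

[LMX26] X. Li, W. Mei, A. Xia, Scaling relations for the three-dimensional Ising model, arXiv:2612.27027.

[MMS77] A. Messager, S. Miracle-Solé, Correlation functions and boundary conditions in the Ising ferromagnet, *J. Stat. Phys.* 17 (1977).

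[MPRVY19] S. Meneses, J. Penedones, S. Rychkov, J. M. Viana Parente Lopes, P. Yvernay, A structural test for the conformal invariance of the critical 3d Ising model, arXiv:1802.02319.

[N75] C. Newman, Inequalities for Ising models and field theories which obey the Lee–Yang theorem, *Comm. Math. Phys.* 41 (1975).

[N80] C. Newman, Normal fluctuations and the FKG inequalities, *Comm. Math. Phys.* 74 (1980).

[Ne73] E. Nelson, Construction of quantum fields from Markoff fields, *J. Funct. Anal.* 12 (1973).

[OAI26] OpenAI, Scale and conformal symmetry in four-dimensional operational quantum field theory, preprint (2026).

[Po70] A. Polyakov, Conformal symmetry of critical fluctuations, *JETP Lett.* 12 (1970).

[Pol88] J. Polchinski, Scale and conformal invariance in quantum field theory, *Nucl. Phys. B* 303 (1988).

[Q26] Z. Qiu, Universal rotational invariance of three-dimensional spin models, arXiv:2612.26587.

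[Sc76] L. Schäfer, Conformal covariance in the framework of Wilson's renormalization group approach, *J. Phys. A* 9 (1976).

[Si80] B. Simon, Correlation inequalities and the decay of correlations in ferromagnets, *Comm. Math. Phys.* 77 (1980).

[So15] H. Sonoda, Construction of the energy-momentum tensor for Wilson actions, arXiv:1504.02831.

[W26] Wang, Strict infrared decay, non-Gaussianity and rotational invariance in the critical three-dimensional Ising model, Hexagon preprint 2612.02303 (2026).

[WK74] K. Wilson, J. Kogut, The renormalization group and the $\epsilon$ expansion, *Phys. Rep.* 12 (1974).
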